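\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MaxRect}{\textsc{Max-Weight Rectangle}}
\newcommand{\MaxSub}{\textsc{Maximum Subarray}}
\newcommand{\MaxSq}{\textsc{Maximum Square Subarray}}
\newcommand{\WDepth}{\textsc{Weighted Depth}}
\newcommand{\PDepth}{\textsc{Paired Depth}}
\newcommand{\Hyper}{\textsc{Max-Plus Hyperproduct}}
\newcommand{\kClique}{\textsc{Max-Weight $k$-Clique}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{Strongly Subquadratic Time for Maximum Weight Rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How fast can one find the heaviest axis-parallel box among $N$ points in $d$ dimensions that carry weights of both signs?

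The best known bound is $O(N^d)$. It was conjectured to be optimal up to subpolynomial factors [Barbay et al., 2014], and this was proved under the \kClique{} hypothesis [Backurs, Dikkala and Tzamos, 2016]. That hypothesis has recently been refuted, which left the conjecture open. We disprove the conjecture in every dimension $d\ge2$, by giving a deterministic algorithm for arbitrary real weights that runs in time $O(N^{d-\eps_d})$ for a constant $\eps_d>0$. We also obtain a polynomial improvement over the $O(n^{d+1})$ bound for the \MaxSq{} problem.

Both algorithms rest on a speedup for $(\max,+)$ products of any fixed number of arrays. All results are unconditional and the proofs are self-contained.
\end{abstract}

\section{Introduction}

In the \MaxRect{} problem we are given $N$ weighted points, and we look for an axis-parallel box whose points have the largest total weight. With weights $\pm1$ it captures the bichromatic discrepancy of boxes, which arises in graphics and learning~\cite{DGM96}. In the plane, the exponent $2$ has not moved for three decades. Barbay, Chan, Navarro and P\'erez-Lantero~\cite{BCNP14} solved the problem in time $O(N^d)$ in $d$ dimensions and conjectured that this is essentially optimal.

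Backurs, Dikkala and Tzamos~\cite{BDT16} supported the conjecture by showing that an $O(N^{d-\eps})$ algorithm would give an $O(n^{k-\eps})$ algorithm for \kClique, for some $k$. Alman and Vassilevska Williams~\cite{AV26} have now found such a clique algorithm. The reduction goes from cliques to boxes, so their result removes the lower bound without providing a faster algorithm for boxes.

In this work we provide one, and so decide the conjecture.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Problem & \textbf{In 2 dimensions} & \textbf{In $d$ dimensions}\\
\hline
\MaxRect & $O(N^2)$ \cite{BCNP14} & $O(N^d)$ \cite{BCNP14,Cha13}\\
on $N$ weighted points & $O(N^{2-\eps})$ \textbf{[this work]} & $O(N^{d-\eps})$ \textbf{[this work]}\\
\hline
\MaxSq & $O(n^3)$ [enumeration] & $O(n^{d+1})$ [enumeration]\\
on arrays of side $n$ & $O(n^{3-\eps})$ \textbf{[this work]} & $O(n^{d+1-\eps})$ \textbf{[this work]}\\
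\hline
\end{tabular}
\caption{Old and new running times. Each $\eps$ is a positive constant that depends on the problem and on $d$. The old bounds were shown to be conditionally tight in~\cite{BDT16}.}
\end{table}

\subsection{Related work on the problems}

Planar algorithms with running time $O(N^2\log N)$ were given by Dobkin, Gunopulos and Maass~\cite{DGM96} for weights $\pm1$, and by Cort\'es et al.~\cite{CDP09} for general weights. The $O(N^d)$ bound of~\cite{BCNP14} treats the $2d$ sides of the box as a point in $2d$ dimensions. This gives an instance of \WDepth, the problem of finding a point covered by weighted boxes of largest total weight. In $k\geq3$ dimensions, \WDepth{} takes time $O(N^{k/2}\log N)$ by the method of Overmars and Yap~\cite{OY91}, and $O(N^{k/2})$ by that of Chan~\cite{Cha13}. To our knowledge, only polylogarithmic improvements over $N^d$ were known, even for $d=2$ and weights $\pm1$.

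The grid version, \MaxSub, reduces in the plane to the $(\min,+)$ matrix product~\cite{TT98} and is therefore strongly subcubic by~\cite{AV26}. Fixing the extent of the subarray in $d-2$ directions extends this to $O(n^{2d-1-\eps})$ in $d$ dimensions. That route does not help with $N$ scattered points, whose grid has side $N$.

\subsection{Our results and techniques}

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is a constant $\eps_d>0$ such that the \MaxRect{} problem on $N$ points in $d$ dimensions with real weights can be solved deterministically in time $O(N^{d-\eps_d})$.
\end{theorem}

The geometric observation behind the theorem is that opposite sides of a box do not interact. Once the box is known to contain the origin, each point constrains only one side in each opposite pair. We confine each of the $2d$ sides to a slab and optimize it there. The gain from moving a side within its slab is then independent of the slab of the opposite side. Apart from some crowded slab pairs, which need separate treatment, the objective thus becomes a sum of $2d$ tables, each of which ignores one variable. Such sums can be maximized at almost no cost per output.

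\begin{theorem}\label{thm:hyper}
For every $h\ge1$ and $\eta>0$ there is a constant $C$ with the following property. Let $n\ge g^C$, and let $W_1,\dots,W_h$ be real-valued functions on $[n]^h\times[g]$ such that $W_i(a,c)$ does not depend on $a_i$. Then
\[
\max_{c\in[g]}\ \bigl(W_1(a,c)+\dots+W_h(a,c)\bigr)
\]
and a maximizing $c$ can be computed for all $a\in[n]^h$ deterministically in total time $O(n^hg^\eta)$.
\end{theorem}

The proof starts from the data structure of~\cite{AV26} for entries of a thin matrix product. We take from that work the use of Sch\"onhage's identity~\cite{Sch81}, which goes back to Coppersmith~\cite{Cop82}, and the idea of precomputing the deep terms of its tensor power while leaving the shallow terms to query time (see also~\cite{KL26}). We prove a variant in which the saving in preprocessing is an arbitrarily large power of the inner dimension. This lets us iterate the construction and handle products of $h$ arrays.

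Real weights are removed by a second induction on $h$. It uses Fredman's trick~\cite{Fre76} and comparisons against pivots, in the spirit of~\cite{GP18,CVX22}. For $h=2$, a deterministic strongly subcubic algorithm over the reals is due to Chan, Itakura, Ma and Yu~\cite{CIMY26a}.

Theorem~\ref{thm:hyper} also applies to a second problem from~\cite{BDT16}.

\begin{theorem}\label{thm:square}
For every $d\ge2$ there is a constant $\eps>0$ such that the \MaxSq{} problem on a $d$-dimensional real array of side $n$ can be solved deterministically in time $O(n^{d+1-\eps})$.
\end{theorem}

Two limitations should be noted. The constants $\eps_d$ are computable but extremely small, even for $d=2$, so the true exponent remains unknown. Also, we improve \WDepth{} only in the paired case of Section~\ref{sec:rect}. Whether the general case can be solved in time $O(N^{k/2-\eps})$ remains open.

\subsection{Hardness assumptions}

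We use no hardness assumption, but two refuted ones are relevant. The first is the \kClique{} hypothesis discussed above. The second is the hyperclique hypothesis. Fischer~\cite{Fis26} showed that $k$-cliques in unweighted $h$-uniform hypergraphs can be counted polynomially faster than by enumeration for all $k>h$. Chan, Itakura, Ma and Yu~\cite{CIMY26b} showed this for $h=3$; see also Alman et al.~\cite{ALPPW26}. The weighted consequences listed in~\cite{Fis26} come from a reduction in~\cite{ABDN18} and require $k>2h$. Boxes lead to the case $k=h+1$, with real weights and a separate answer for each hyperedge, and Theorem~\ref{thm:hyper} is designed for that case.

\section{Preliminaries}

\subsection{Problems studied in this work}

\begin{definition}[\MaxRect{} problem]
The input is a list of $N$ weighted points in $\mathbb{R}^d$. The output is a closed axis-parallel box that maximizes the sum of the weights of the points in it.
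\end{definition}

\begin{definition}[\MaxSq{} problem]
The input is a real array indexed by $[n]^d$. The output is a nonempty contiguous subarray with $d$ equal sides and maximum sum.
\end{definition}

\begin{definition}[\Hyper{} problem]
The input consists of functions $W_1,\dots,W_h$ on $[n]^h\times[g]$, where $W_i(a,c)$ does not depend on $a_i$ and is stored as an array with $n^{h-1}g$ entries. Put $S(a,c)=\sum_iW_i(a,c)$. The output is, for each $a$, an index $c$ that maximizes $S(a,c)$.
\end{definition}

\subsection{Model of computation}

We use a RAM with words of logarithmic length. All auxiliary integers are polynomially bounded. Weights are only added, subtracted and compared, at unit cost, so for polynomially bounded integer weights our algorithms run on the ordinary word RAM.

All statements about weights are proved for an arbitrary totally ordered abelian group $\GG$. This permits two standard devices. We can break ties by passing to $\GG\times\ZZ$ with the lexicographic order. We can represent the weight $-\infty$ by $(-1,0)\in\ZZ\times\GG$. Maximizers are stored along with maxima throughout.

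\paragraph*{Notation} We write $[n]=\{1,\dots,n\}$. For a statement $P$, the value $[P]$ is $1$ if $P$ holds and $0$ otherwise. A function \emph{omits} a variable if it does not depend on it. Inequalities between vectors are coordinatewise. The symbols $d,k,h,\eta,\Gamma$ denote constants, on which the $O$-notation may depend.

\section{Algorithm for the \MaxRect{} problem}\label{sec:rect}

In this section we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:hyper}. We go through an intermediate problem. Put $k=2d$, and for $i\in[k]$ let $i'$ be its \emph{partner}, the index with $|i-i'|=d$.

\begin{definition}[\PDepth{} problem]
The input is a list of $N$ points $p\in\{0,\dots,N\}^k$ with weights $w_p$, such that $p_i=0$ or $p_{i'}=0$ for every $p$ and $i$. The task is to maximize
\[
f(x)=\sum_pw_p\,[x\ge p]\qquad\text{over }x\in\{0,\dots,N\}^k.
\]
\end{definition}

An arrow $A\Rightarrow B$ in a heading means that $A$ is reduced to $B$.

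\subsection{\MaxRect{} $\Rightarrow$ \PDepth}

Let $T_j(N)$ be the time needed when the box $\prod_i[l_i,u_i]$ must satisfy $l_i\le0\le u_i$ for all $i\le j$. For $j<d$, translate the points so that their median on axis $j+1$ is $0$. An optimal box either contains $0$ on this axis or lies strictly on one side of it. In the latter case we recurse on the points of that side and clip the resulting box to that side. Hence
\[
T_j(N)\le2T_j(N/2)+T_{j+1}(N)+O(N\log N).
\]
A bound $T_d(N)=O(N^\beta)$ with $\beta>1$ therefore gives $T_0(N)=O(N^\beta)$.

For a box containing the origin, set $x_i=u_i$ and $x_{i+d}=-l_i$. Map each input point $z$ to the point $p$ with $p_i=\max(z_i,0)$ and $p_{i+d}=\max(-z_i,0)$. Then $z$ lies in the box if and only if $x\ge p$. Replacing the positive coordinates by their ranks gives an instance of \PDepth.

\subsection{Maximizing over the cells of a grid}

We say that $p$ \emph{cuts} an integer interval $I$ on axis $i$ if $\min I<p_i\le\max I$. If $p$ does not cut $I$, then $[x_i\ge p_i]$ is constant for $x_i\in I$. Starting a new interval at every $q$-th of the sorted values $p_i$ partitions an axis into at most $N/q+1$ intervals, each cut by at most $q$ points.

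A \emph{prefix tree} is a balanced search tree that stores weighted keys and maintains the function $y\mapsto{}$(total weight of the keys that are at most $y$). Each node records its total weight and its largest prefix sum. An insertion, or a query for the maximum of the function on an interval, then takes logarithmic time.

The following lemma is a form of the method of Overmars and Yap~\cite{OY91}. It does not need the partner condition.

\begin{lemma}\label{lem:oy}
Let $m\ge2$ be a constant and let $N\le q^2$. Let $f(y)=\sum_pw_p[y\ge p]$ be given by at most $N$ points of $\{0,\dots,N\}^m$, and let each axis be partitioned into $O(q)$ intervals. The maxima of $f$ on all cells of the resulting grid can be computed in total time $O(q^m\log q)$.
\end{lemma}

\begin{proof}
Refine the partitions so that every interval is cut by at most $q$ points. Choose intervals $J_1,\dots,J_m$ in turn. Here $J_t$ ranges over the intervals of axis $t$, split further at the coordinate $p_t$ of each point that cuts one of $J_1,\dots,J_{t-1}$. There are $O(q)$ choices at each step. The boxes $J_1\times\dots\times J_m$ form a refinement of the grid, and no point cuts two sides of such a box.

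On such a box, $f(y)=f_1(y_1)+\dots+f_m(y_m)$. For $t<m$, the function $f_t$ comes from the points that cut $J_t$ and satisfy $p_u\le\min J_u$ for all $u\ne t$. The function $f_m$ comes from all points with $p_u\le\min J_u$ for all $u<m$. If each $f_t$ is held in a prefix tree, then $m$ queries give the maximum on the box.

Fix $J_1,\dots,J_{m-2}$ and move $J_{m-1}$ from left to right. The tree for $f_m$ receives at most $N$ insertions in total. For each $J_{m-1}$, start new trees for $f_1,\dots,f_{m-1}$ and move $J_m$ from left to right. These trees receive $O(q)$ insertions. So each of the $O(q^{m-2})$ choices of $J_1,\dots,J_{m-2}$ costs $O(q^2\log q)$.
\end{proof}

\subsection{\PDepth{} $\Rightarrow$ \Hyper}

Let $\delta>0$ be a constant that is small enough in terms of $d$, and assume that $N$ is large. Set
\[
\mu=\lceil N^\delta\rceil,\qquad\tau=\mu^{4d},\qquad q=\lceil\sqrt{N\mu}\,\rceil,\qquad r=\lfloor N/q\rfloor+1=\Theta\bigl(\sqrt{N/\mu}\,\bigr).
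\]
Partition each axis into exactly $r$ intervals, called \emph{slabs}, each cut by at most $q$ points. A \emph{cell} $a\in[r]^k$ is a choice of slabs $I_1,\dots,I_k$, one on each axis. Let $P_i$ be the set of points that cut $I_i$. We presort this set by the $i$-th coordinate, for every slab. The partner condition gives the following fact:
\begin{equation}\label{eq:partner}
p\in P_i\quad\Longrightarrow\quad p_{i'}=0,\ \text{ so $p$ cuts no slab on axis $i'$ and }x_{i'}\ge p_{i'}\text{ always holds.}
\end{equation}

The \emph{load} of a pair of slabs $(I_i,I_j)$ on different axes is $|P_i\cap P_j|$. A point cuts at most one slab per axis, so the loads of all pairs sum to at most $k^2N$. A pair is \emph{heavy} if its load exceeds $\tau$. A cell is \emph{light} if none of its pairs is heavy. The next two lemmas together cover all cells.

\begin{lemma}\label{lem:light}
The maximum of $f$ over all light cells can be found in time $O(N^d/\mu^{d-1})$.
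\end{lemma}

\begin{proof}
Let $a$ be a light cell. The \emph{signature} of $x\in I_1\times\dots\times I_k$ is the vector $c=(c_{ij})_{i\ne j}$ defined by
\[
c_{ij}=|\{p\in P_i\cap P_j:\ p_i\le x_i\}|\in\{0,\dots,\tau\}.
\]
There are $g=(\tau+1)^{k(k-1)}$ candidate signatures. Let $J_i(a,c)$ be the set of $x_i\in I_i$ that are consistent with the numbers $c_{ij}$, $j\ne i$. It is an interval, possibly empty, and it omits $a_{i'}$ by~\eqref{eq:partner}. The points with signature $c$ form the box $\prod_iJ_i(a,c)$. On this box we split $f$ according to the slabs that each input point cuts.
\begin{itemize}
\item The points that cut no slab of $a$ contribute the constant $f_0(a)=f(\min I_1,\dots,\min I_k)$.
\item The points that cut only $I_i$ contribute a function $f_i(a,x_i)$. By~\eqref{eq:partner} it omits $a_{i'}$.
\item Consider a point $p$ that cuts at least two slabs, and let $i<j$ be the first two axes on which it does so. If $p\notin P_l$, then $[x_l\ge p_l]$ is determined by $I_l$. If $p\in P_l$ and $l\ne i$, then $x_l\ge p_l$ exactly when $p$ is among the first $c_{li}$ points of $P_l\cap P_i$ in the order of coordinate $l$. In the same way, $c_{ij}$ determines $[x_i\ge p_i]$. Let $m_i(a,c)$ be the total contribution, computed by these rules, of such points with first axis $i$. By~\eqref{eq:partner} it also omits $a_{i'}$.
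\end{itemize}
Define
\[
W_i(a,c)=m_i(a,c)+\max_{x_i\in J_i(a,c)}f_i(a,x_i),
\]
where the maximum of the empty set is $-\infty$. Then
\[
\max_{x\in I_1\times\dots\times I_k}f(x)=f_0(a)+\max_c\sum_{i=1}^kW_i(a,c).
\]
The definition of $W_i$ involves only the pairs $(I_i,I_j)$. We use it for every cell in which none of these pairs is heavy, and set $W_i=0$ for the other cells. Then $W_i$ omits $a_{i'}$ on all of $[r]^k$. Since $i\mapsto i'$ is a permutation, this is a \Hyper{} instance with $h=k$ and $n=r$. We ignore its answers for cells that are not light.

To build $W_i$, fix all slabs except $I_{i'}$. The points of the sets $P_i\cap P_j$ split $I_i$ into $O(\tau)$ pieces, and one scan of $P_i$ gives the maximum of $f_i$ on each piece. All $g$ entries then take further time $\tau^{O(1)}$, which is $O(q)$ when $\delta$ is small. The tables therefore cost $O(r^{k-1}q)=O(r^k\mu)$. All values $f_0(a)$ are obtained by prefix sums in time $O(r^k+N\log N)$.

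We have $g\le\mu^{(4d+1)k^2}$. Apply Theorem~\ref{thm:hyper} with $\eta=1/((4d+1)k^2)$. Its constant $C$ depends only on $d$, so $r\ge g^C$ when $\delta$ is small. The total time is $O(r^k\mu)=O(N^d/\mu^{d-1})$.
\end{proof}

\begin{lemma}\label{lem:heavy}
Let $(I_i,I_j)$ be a heavy pair with load $\nu$. The maximum of $f$ subject to $x_i\in I_i$ and $x_j\in I_j$ can be found in time $O(q^{k-2}\nu/\sqrt\tau)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:partner}, the indices $i,j,i',j'$ are distinct. Let $y$ denote the $k-2$ coordinates other than $x_i$ and $x_j$. Write $f=f^A+f^B+f^R$, where the three parts come from $P_i\setminus P_j$, from $P_j$, and from the remaining points. Under our restriction $f^R$ depends only on $y$.

The points of $P_i\cup P_j$ split each axis of $y$ into at most $2q+1$ intervals. The functions $f^A$ and $f^B$ depend on $y$ only through its cell $b$ in this grid. The points of $P_i\cap P_j$ split $I_i$ into at most $\nu+1$ pieces, and $f^B$ depends on $x_i$ only through its piece $c$. Also, $f^A$ omits $x_j$. Hence
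\[
H(b):=\max_{x_i,x_j}\,(f^A+f^B)=\max_c\,\bigl(A(b,c)+B(b,c)\bigr),
\]
where $A(b,c)=\max_{x_i\in c}f^A$ and $B(b,c)=\max_{x_j\in I_j}f^B$. By~\eqref{eq:partner}, $A$ omits $b_{i'}$ and $B$ omits $b_{j'}$.

For each choice of $b$ without $b_{i'}$, one scan of $P_i$ gives all values $A(b,\cdot)$. For each choice of $b$ without $b_{j'}$, we get all values $B(b,\cdot)$ by moving $c$ from left to right and inserting points of $P_j$ into a prefix tree. Both tables together take time $O(q^{k-2}\log N)$.

Now fix the $k-4$ coordinates of $b$ other than $b_{i'}$ and $b_{j'}$, and divide the pieces into $O(\nu/\tau)$ groups of at most $\tau$. Apply Theorem~\ref{thm:hyper} to each group, with $h=2$, $n=2q+1$, $g=\tau$ and $\eta=1/2$. This is allowed when $\delta$ is small. It gives all values $H(b)$ in total time $O(q^{k-2}\nu/\sqrt\tau)$.

Lemma~\ref{lem:oy} gives $\max_{y\in b}f^R(y)$ for all $b$ in time $O(q^{k-2}\log N)$. We add $H(b)$ and maximize over $b$. The stated bound follows because $\nu/\sqrt\tau\ge\sqrt\tau\ge\log N$.
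\end{proof}

Summing Lemma~\ref{lem:heavy} over all heavy pairs gives time
\[
O\bigl(q^{k-2}N/\sqrt\tau\bigr)=O\bigl(N^d\mu^{d-1}/\mu^{2d}\bigr).
\]
Together with Lemma~\ref{lem:light}, this solves \PDepth{} in time $O(N^{d-(d-1)\delta})$ and proves Theorem~\ref{thm:main}.

\section{Algorithm for the \Hyper{} problem}\label{sec:hyper}

In this section we prove Theorem~\ref{thm:hyper}. By padding, we may assume that $n$ and $g\geq2$ are powers of two. We replace the weights by integer functions of the following kind.

\begin{definition}[Width]
A \emph{representation of width $D$} of a function $F:[n]^h\to\ZZ$ consists of functions $X_1,\dots,X_h:[n]^h\to\ZZ^D$ such that $X_i$ omits $a_i$ and
\[
F(a)=\sum_{\rho=1}^D\ \prod_{i=1}^hX_i(a)[\rho].
\]
\end{definition}

Widths add under sums and multiply under products. The resulting representations can be written down in time linear in their size, and any representation can be padded with zeros. The following lemma is proved in Section~\ref{sec:thin}.

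\begin{lemma}\label{lem:thin}
For all $h\ge1$ and $\eta,\Gamma>0$ there is a constant $C$ with the following property. If $D\ge2$ and $n\ge D^C$ are powers of two, then a representation of width $D$ of $F$ can be preprocessed in time $O(n^h/D^\Gamma)$ so that any value $F(a)$ can be computed in time $O(D^\eta)$.
\end{lemma}

Given a \Hyper{} instance, order $[g]$ by increasing $S(a,c)$, breaking ties by $c$. Denote this order by $\prec_a$, and let $\pi_a(c)\in[g]$ be the position of $c$ in it. Add sentinels $-\infty$ and $+\infty$ at positions $0$ and $g+1$. After absorbing the tie-breaking into $W_1$, we have Fredman's reformulation
\begin{equation}\label{eq:fredman}
c\prec_ac'\iff\sum_{i=1}^h\bigl(W_i(a,c')-W_i(a,c)\bigr)>0.
\end{equation}

We need two intermediate problems.

\begin{definition}[\textsc{Moments} problem]
Preprocess a \Hyper{} instance for the following queries. A query consists of $a\in[n]^h$, two indices or sentinels $p,p'$, a dyadic interval $I\subseteq[g]$ and $j\in\{0,1,2\}$. Its answer is
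\[
\sum_{c\in I}\,[p\prec_ac]\,[c\prec_ap']\ \pi_a(c)^j.
\]
\end{definition}

\begin{definition}[\textsc{Majorant} problem]
The input consists of powers of two $K,s\ge2$ and functions $W_1,\dots,W_h:[n]^h\to\GG$ such that $W_i$ omits $a_i$. The task is to find $U:[n]^h\to\{0,1\}$ such that $U(a)=1$ whenever $\sum_iW_i(a)>0$, and $U(a)=1$ for at most $n^h/K$ other points. The grid $[n]^h$ is partitioned into cubes of side $s$, and $U$ is output as one representation for each cube.
\end{definition}

We prove the following two statements for all $h\ge1$.
\begin{description}
\item[$\mathrm{Mom}(h)$:] For every $\eta>0$ there is $C$ such that, for $n\ge g^C$, \textsc{Moments} can be solved with preprocessing time $O(n^hg^\eta)$ and query time $O(g^\eta)$.
\item[$\mathrm{Maj}(h)$:] There are positive integers $\kappa$ and $C$ such that, for $n\ge s^C$, \textsc{Majorant} can be solved in time $O(n^hK^\kappa/\sqrt s)$, using representations of width $K^\kappa$ with entries in $\{0,1\}$.
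\end{description}
It is important that the width in $\mathrm{Maj}(h)$ does not grow with $s$. The statement $\mathrm{Maj}(1)$ holds because $W_1$ is then constant. The rest of the proof has three steps:
\begin{enumerate}
\item $\mathrm{Mom}(h)$ implies Theorem~\ref{thm:hyper} for $h$.
\item $\mathrm{Maj}(h)$ implies $\mathrm{Mom}(h)$.
\item $\mathrm{Maj}(h)$ and $\mathrm{Mom}(h)$ together imply $\mathrm{Maj}(h+1)$.
\end{enumerate}

\subsection{\Hyper{} $\Rightarrow$ \textsc{Moments}}

Fix $a$ and start with $p=-\infty$. Suppose that $\ell\geq1$ indices lie above $p$ in $\prec_a$. Their average position is $g-(\ell-1)/2$. Queries with $p'=+\infty$ and $j=0,1$ give the number and the average position of those among them that lie in a dyadic interval.

Starting from $I=[g]$, repeatedly pass to a half of $I$ that contains such indices and in which their average position is at least as large as in $I$. This ends at an index with at most $(\ell-1)/2$ indices above it. Make it the new $p$ and repeat. After $O(\log^2g)$ queries, $p$ is the maximizer. Using $\mathrm{Mom}(h)$ with $\eta/2$ gives total time $O(n^hg^\eta)$.

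\subsection{\textsc{Moments} $\Rightarrow$ \textsc{Majorant}}

Let $\kappa$ be as in $\mathrm{Maj}(h)$, and set
\[
K=g^6,\qquad D=g^3K^{4\kappa},\qquad s=D^\sigma.
\]
Here $\sigma\ge2$ is an integer at least as large as the constant of Lemma~\ref{lem:thin} for the parameters $h$, $\eta/(3+24\kappa)$ and $\Gamma=1$. We require $n\ge s^C$ with $C$ from $\mathrm{Maj}(h)$, which is a fixed power of $g$.

For each pair $c\ne c'$, apply $\mathrm{Maj}(h)$ to~\eqref{eq:fredman} and obtain $U_{c,c'}(a)\ge[c\prec_ac']$. This takes total time $O(g^2n^hK^\kappa/\sqrt s)=O(n^h)$. Call $a$ \emph{bad} if one of these inequalities is strict. At most $g^2n^h/K=n^h/g^4$ points are bad. Since the errors are one-sided, $a$ is bad if and only if
\begin{equation}\label{eq:bad}
\sum_{c\ne c'}U_{c,c'}(a)>\binom g2.
\end{equation}

There are $O(g^3)$ query types $(p,p',I,j)$. Since $\pi_a(c)=\sum_{c'}[c'\preceq_ac]$, the answer to each type is a sum of at most $g^3$ products of at most four bits $[c\prec_ac']$. Replace each bit by $U_{c,c'}(a)$. The resulting function is correct at every point that is not bad, and it has width at most $D$ on each cube. The left side of~\eqref{eq:bad} also has width at most $D$.

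Preprocess all these functions on all cubes by Lemma~\ref{lem:thin}. This takes time
\[
O\bigl(g^3\,(n/s)^h\,(s^{h-1}D+s^h/D)\bigr)=O(n^h),
\]
and afterwards an evaluation takes time $O(g^\eta)$. Test~\eqref{eq:bad} at every $a$, in total time $O(n^hg^\eta)$. At each bad point, compute and store all answers directly in time $O(g^4)$. This adds $O(n^h)$ and proves $\mathrm{Mom}(h)$.

\subsection{\textsc{Majorant} with $h+1$ variables $\Rightarrow$ \textsc{Moments} and \textsc{Majorant} with $h$ variables}

Write a point of $[n]^{h+1}$ as $(a,c)$, and put $S(a,c)=\sum_{i\le h}W_i(a,c)$. The function $W_{h+1}$ depends only on $a$. Call $(a,c)$ \emph{positive} if $S(a,c)+W_{h+1}(a)>0$.

Divide the range of $c$ into $n/s$ blocks of length $s$. It suffices to treat one block, identified with $[s]$, in time $O(n^hK^{O(1)}\sqrt s)$, with width $K^{O(1)}$ and at most $n^hs/K$ errors. On the block, $W_1,\dots,W_h$ form a \Hyper{} instance with $g=s$. We preprocess it by $\mathrm{Mom}(h)$ with $\eta=1/4$.

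For $R\subseteq[s]$, a \emph{gap} of $R$ at $a$ is a maximal run of indices outside $R$ that are consecutive in $\prec_a$.

\begin{lemma}\label{lem:net}
In time $O(n^hK^{O(1)}\sqrt s)$ we can find $R\subseteq[s]$ with $|R|\le96K^4$ such that the length of the longest gap at $a$, summed over all $a$, is at most $n^hs/(2K)$.
\end{lemma}

\begin{proof}
Let $\Sigma_j$ be the sum of the $j$-th powers of the gap lengths, over all $a$ and all gaps. Let $u(R)$ count the triples $(a,c_1,c_2)$ such that $c_1\preceq_ac_2$ lie in a common gap. Then $u(\emptyset)\le n^hs^2$. Adding an index $c\notin R$ to $R$ decreases $u$ by
\[
\gamma(c)=\sum_a\bigl(\pi_a(c)-\pi_a(p)\bigr)\bigl(\pi_a(p')-\pi_a(c)\bigr),
\]
where $p$ and $p'$ are the two consecutive members of $R\cup\{\pm\infty\}$ that enclose $c$ in $\prec_a$. Put $\gamma(c)=0$ for $c\in R$. A gap of length $\ell$ contributes $\sum_{j=1}^\ell j(\ell+1-j)\ge\ell^3/6$ to $\sum_c\gamma(c)$. So the average of $\gamma$ is at least $\Sigma_3/(6s)$.

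For a dyadic interval $I$, we can compute $\sum_{c\in I}\gamma(c)$ with $O(|R|+1)$ queries for each $a$. First obtain the positions of the members of $R$, by queries on singleton intervals, and sort them. Then ask for the three moments in each gap. By repeatedly passing to the half of $I$ with the larger sum, we find an index $c$ for which $\gamma(c)$ is at least average, and we add it to $R$. We do this for $96K^4$ rounds. The time is $O(n^hK^{O(1)}s^{1/4}\log s)$.

Suppose that $\Sigma_2>n^hs^2/(4K^2)$ at the end. Since $\Sigma_2$ never increases, this holds in every round. By Cauchy--Schwarz and $\Sigma_1\le n^hs$, we then have $\Sigma_3\ge\Sigma_2^2/\Sigma_1>n^hs^3/(16K^4)$. So every round decreases $u$ by more than $n^hs^2/(96K^4)$, and $u$ becomes negative, which is impossible.

Hence $\Sigma_2\le n^hs^2/(4K^2)$. By Cauchy--Schwarz again, the longest gaps have total length at most $\sqrt{n^h\Sigma_2}\le n^hs/(2K)$.
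\end{proof}

For each $a$, scan $R$ to find the $\prec_a$-largest $p\in R$ for which $(a,p)$ is not positive. Call it $p(a)$, and put $p(a)=-\infty$ if there is none. The positive indices form an upper set in $\prec_a$. So every positive $(a,c)$ satisfies $p(a)\prec_ac$, and all other $c$ with $p(a)\prec_ac$ lie in a single gap.

For $p\in R$ and $c\ne p$, apply $\mathrm{Maj}(h)$ to~\eqref{eq:fredman}, with parameters $K'=256K^5$ and $s$, to obtain $U_{p,c}(a)\ge[p\prec_ac]$. Put $U_{p,p}=0$ and $U_{-\infty,c}=1$, and define
\[
U(a,c)=\sum_{p\in R\cup\{-\infty\}}[p(a)=p]\cdot U_{p,c}(a).
\]
This function takes values in $\{0,1\}$ and equals $1$ at all positive points. The number of other points where it equals $1$ is at most
\[
\frac{n^hs}{2K}+\frac{|R|\,s\,n^h}{K'}\le\frac{n^hs}{K}.
\]

The factor $[p(a)=p]$ omits $c$. On a cube, the $h$ factors in the representation of $U_{p,c}(a)$, viewed as functions of $(a,c)$, omit $a_1,\dots,a_h$ respectively. So $U$ has width $(|R|+1)K'^{\kappa}=K^{O(1)}$ on each cube of side $s$, with entries in $\{0,1\}$.

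The calls to $\mathrm{Maj}(h)$ take time $O(|R|\,s\cdot n^hK'^{\kappa}/\sqrt s)=O(n^hK^{O(1)}\sqrt s)$, and writing the representations takes time $O(n^hK^{O(1)})$. Both subroutines require only that $n$ be at least a fixed power of $s$. This proves $\mathrm{Maj}(h+1)$ and completes the proof of Theorem~\ref{thm:hyper}.

\section{Data structure for functions of small width}\label{sec:thin}

In this section we prove Lemma~\ref{lem:thin}. We first show that all entrywise products $x_a\circ y_b$ of two families of short vectors are sparse combinations of a small dictionary. We then use the dictionary to remove one variable at a time.

\subsection{A dictionary for entrywise products}

\begin{lemma}\label{lem:dict}
For all $\eta,\Gamma>0$ there is a constant $C$ such that the following holds for $D=2^m\ge2$ and $n\ge D^C$. Given $x_1,\dots,x_n,y_1,\dots,y_n\in\ZZ^D$, we can compute in time $O(n^2/D^\Gamma)$ a family of $O(n^2/D^\Gamma)$ vectors $v_e\in\ZZ^D$ such that
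\[
x_a\circ y_b=\sum_{j=1}^J\lambda_j(a,b)\,v_{e_j(a,b)}\qquad\text{for all }a,b\in[n],
\]
with $J=O(D^\eta)$. After this preprocessing, each index $e_j(a,b)$ and each integer $\lambda_j(a,b)$ is available in constant time. The indices $e_j(a,b)$ do not depend on the input vectors.
\end{lemma}

\begin{proof}
\textbf{Step 1: an identity for vectors of length two.} This step is a form of Sch\"onhage's identity. Let $E=\{0,1,2\}$. For $x,y\in\ZZ^2$, define arrays indexed by $E\times E$:
\[
p_x=\begin{pmatrix}0&-x[1]&-x[2]\\0&x[1]&0\\0&0&x[2]\end{pmatrix},\qquad
q_y=\begin{pmatrix}0&0&0\\-y[1]&y[1]&0\\-y[2]&0&y[2]\end{pmatrix}.
\]
The columns of $p_x$ and the rows of $q_y$ sum to zero, and $\sum_{\alpha,\beta}p_x(\alpha,\beta)q_y(\alpha,\beta)=\langle x,y\rangle$.

Let $L$ be a constant, and put $A=[L]\times E^{L-1}$ and $B=E^{L-1}$. Take vectors $x_a,y_b\in\ZZ^2$ for $a\in A$ and $b\in B$. Write $u_{-\ell}$ for the tuple $u$ with coordinate $\ell$ deleted. For $\omega=(u,v)\in E^L\times E^L$, define the linear forms
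\[
\Phi_\omega=\sum_{\ell=1}^Lp_{x_{(\ell,u_{-\ell})}}(u_\ell,v_\ell),\qquad
\Psi_\omega=\sum_{\ell=1}^Lq_{y_{v_{-\ell}}}(u_\ell,v_\ell).
\]
Fix $a=(\ell,\bar u)$ and $b$. Let $\Omega(a,b)$ be the set of the nine pairs $(u,v)$ with $u_{-\ell}=\bar u$ and $v_{-\ell}=b$, and parametrize them by $(\alpha,\beta)=(u_\ell,v_\ell)$. The summands with index other than $\ell$ omit $\beta$ in $\Phi_\omega$ and omit $\alpha$ in $\Psi_\omega$. Thus, on $\Omega(a,b)$,
\[
\Phi_\omega=p_{x_a}(\alpha,\beta)+\xi(\alpha),\qquad\Psi_\omega=q_{y_b}(\alpha,\beta)+\zeta(\beta),
\]
for linear forms $\xi(\alpha)$ in the $x$'s and $\zeta(\beta)$ in the $y$'s. Multiply these and sum over $\alpha$ and $\beta$. The two mixed terms vanish because of the zero column and row sums, and we obtain
\begin{equation}\label{eq:base}
\langle x_a,y_b\rangle=\sum_{\omega\in\Omega(a,b)}\Phi_\omega\Psi_\omega\ -\ \Bigl(\sum_\alpha\xi(\alpha)\Bigr)\Bigl(\sum_\beta\zeta(\beta)\Bigr).
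\end{equation}
Call the products $\Phi_\omega\Psi_\omega$ \emph{shared}, and call the last summand \emph{private}. Over all pairs $(a,b)$ there are only $9^L=(9/L)\,|A||B|$ shared products.

\medskip\noindent\textbf{Step 2: tensor powers.} Now take vectors $x_a,y_b\in\ZZ^D$ for $a\in A^m$ and $b\in B^m$. Put $n_1=|A|^m$ and $n_2=|B|^m$. The matrix of the bilinear form $\langle x_a,y_b\rangle$ is the Kronecker product, over $i\in[m]$, of the matrices of the forms~\eqref{eq:base} for $(a_i,b_i)$.

Let $t=\lceil\theta m\rceil$ for a constant $\theta\in(0,1)$. Expand the $m$ factors from left to right using~\eqref{eq:base}, and stop expanding a term as soon as it contains $t$ shared factors. This writes $\langle x_a,y_b\rangle$ as a sum of terms of two kinds.
\begin{itemize}
\item A \emph{shallow} term has fewer than $t$ shared factors, and all its other factors are private. It is a single product $\phi(x)\psi(y)$ of linear forms.
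\item A \emph{deep} term has shared factors on a set $Z\subseteq[m]$ of size $t$. Its other factors are private before $\max Z$ and unexpanded after it. It is a sum of at most $2^m=D$ products of linear forms.
\end{itemize}
The number of terms for one pair $(a,b)$ is
\[
J=\sum_{j\le t}\binom mj9^j\le(9/\theta)^t(1+\theta)^m=O\bigl((27/\theta)^{\theta m}\bigr).
\]
We choose $\theta$ small enough that this is $O(D^\eta)$.

A deep term is determined by $Z$, by the chosen $\omega_i$ for $i\in Z$, and by the pairs $(a_i,b_i)$ for $i\notin Z$. So the number of distinct deep terms, over all $(a,b)$, is at most $2^m(9/L)^tn_1n_2$. We choose $L$ with $(L/9)^\theta\ge2^{\Gamma+3}$, which makes this number at most $n_1n_2/D^{\Gamma+2}$.

Both $\theta$ and $L$ are constants. Hence $n_1$, $n_2$, the number of linear forms, their coefficients, and the time to list all terms for all pairs are bounded by $D^{O(1)}$.

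\medskip\noindent\textbf{Step 3: the dictionary.} Divide the given $x$'s into blocks of size $n_1$ and the given $y$'s into blocks of size $n_2$, padding with zero vectors. For a $y$-block and $\rho\in[D]$, let $y^{(\rho)}$ be obtained by setting all coordinates other than $\rho$ to zero. Then $\langle x_a,y_b^{(\rho)}\rangle=(x_a\circ y_b)[\rho]$.

Evaluate all linear forms of Step 2 on every $x$-block and on every $y^{(\rho)}$. This takes time $nD^{O(1)}$. The dictionary has two parts.
\begin{itemize}
\item For each pair of blocks and each deep term, it contains the vector of values of that term on $(x,y^{(\rho)})$, for $\rho\in[D]$. Each such vector takes time $O(D^2)$, and it is used with coefficient $1$.
\item For each $y$-block and each shallow term $\phi\psi$, it contains the vector $(\psi(y^{(\rho)}))_{\rho\in[D]}$. This vector is used with the stored coefficient $\phi(x)$.
\end{itemize}
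The size and the construction time are $O(n^2/D^\Gamma+nD^{O(1)})$, which is $O(n^2/D^\Gamma)$ for large $C$. The indices $e_j(a,b)$ are determined by the block numbers and the lists from Step 2.
\end{proof}

\subsection{Width $D$ in $h$ variables $\Rightarrow$ width $D$ in $h-1$ variables}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
We use induction on $h$. For $h=1$ the function is constant and is computed in time $O(D)$. For $h=2$, apply Lemma~\ref{lem:dict} with $\Gamma+1$ and store the coordinate sum of each dictionary vector.

Let $h\ge3$. Choose an integer $C'\ge\Gamma+\eta+1$ that is a valid constant for the parameters $(h-1,\ \eta/2,\ \Gamma+\eta)$, and put $s=D^{C'}$. Write $a=(b,z)$, where $b=(a_1,a_2)$ and $z\in[n]^{h-2}$.

For fixed $z$, the vector $X_1$ depends only on $a_2$, and $X_2$ depends only on $a_1$. Apply Lemma~\ref{lem:dict} to these two families with parameters $\eta/2$ and $\Gamma+C'$. Over all $z$ this takes time $O(n^h/D^\Gamma)$. The indices $e_j(b)$ are the same for every $z$, so
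\begin{equation}\label{eq:reduce}
F(b,z)=\sum_{j=1}^J\lambda_j(b,z)\,F_{e_j(b)}(b,z),\qquad
F_e(b,z)=\sum_{\rho=1}^Dv_e(z)[\rho]\prod_{i=3}^hX_i(b,z)[\rho],
\end{equation}
with $J=O(D^{\eta/2})$.

For each dictionary index $e$, divide the pairs $(b,j)$ with $e_j(b)=e$ into groups of size $s$, padding the last group by repetition. The dictionary has $O(n^2/s)$ indices, so there are $O(n^2J/s)$ groups in total. We form the groups, and record the location of each pair, in time $O(n^2J)$. This is $O(n^h/D^\Gamma)$ because $h\ge3$ and $C$ is large. We also divide the range of $z$ into $(n/s)^{h-2}$ cubes of side $s$.

Identify the product of a group and a cube with $[s]^{h-1}$, where the first coordinate selects a member of the group. On this set, \eqref{eq:reduce} is a representation of $F_e$ of width $D$. Indeed, $v_e(z)$ omits the first coordinate, and $X_i$ omits $a_i$ for $i\geq3$. We copy this representation in time $O(s^{h-2}D)$ and preprocess it by induction. The total time is
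\[
O\left(\frac{n^2J}{s}\cdot\Bigl(\frac ns\Bigr)^{h-2}\cdot\frac{s^{h-1}}{D^{\Gamma+\eta}}\right)=O\Bigl(\frac{n^h}{D^\Gamma}\Bigr).
\]
By~\eqref{eq:reduce}, a value of $F$ takes $J$ queries, each of time $O(D^{\eta/2})$.

Each level of the induction multiplies two input entries and a coefficient of size $D^{O(1)}$, and adds $D^{O(1)}$ such products. There are $O(1)$ levels, so all integers remain polynomially bounded.
\end{proof}

\section{Algorithm for the \MaxSq{} problem}

In this section we prove Theorem~\ref{thm:square} by a direct reduction to \Hyper. Let $F$ be the array of prefix sums, indexed by $\{0,\dots,n\}^d$. Put $h=2^d$ and list $\{0,1\}^d$ as $j^1,\dots,j^h$. Let $F_t=(-1)^{d-\|j^t\|_1}F$ on $\{0,\dots,n\}^d$, and let $F_t=-\infty$ elsewhere. By inclusion--exclusion, the task is to maximize
\[
\sum_{t=1}^hF_t(z+\Delta j^t)\qquad\text{over }z\in\ZZ^d\text{ and integers }\Delta\ge1.
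\]

Let $C\ge1$ be the constant of Theorem~\ref{thm:hyper} for $h$ and $\eta=1/2$. Set $s=\lceil n^{1/(h+1)}\rceil$ and $g=\lfloor s^{1/C}\rfloor$, so that $gs^h=O(n)$. We substitute
\[
\Delta=\Delta_0+c+\sum_{u=1}^ha_u\,g\,s^{u-1},\qquad z=z_0-\sum_{u=1}^ha_u\,g\,s^{u-1}j^u,
\]
where $0\le c<g$, $0\le a_u<s$, and $\Delta_0$ is a positive integer with $gs^h$ dividing $\Delta_0-1$. Every pair $(z,\Delta)$ has exactly one such expression. The pairs that describe subarrays use $O(n^d)$ values of $z_0$ and $O(n/(gs^h))$ values of $\Delta_0$. Moreover,
\[
z+\Delta j^t=z_0+(\Delta_0+c)j^t+\sum_{u=1}^ha_u\,g\,s^{u-1}(j^t-j^u)
\]
omits $a_t$. So each choice of $(z_0,\Delta_0)$ gives a \Hyper{} instance on $[s]^h\times[g]$, which we build and solve in time $O(s^h\sqrt g)$. The total time is $O(n^{d+1}/\sqrt g)$, and the theorem follows with $\eps=1/(2C(h+1))$.

\begin{thebibliography}{ALPPW26}\small

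\bibitem[ABDN18]{ABDN18} A.~Abboud, K.~Bringmann, H.~Dell and J.~Nederlof. More consequences of falsifying SETH and the orthogonal vectors conjecture. \emph{STOC}, 2018.

\bibitem[ALPPW26]{ALPPW26} J.~Alman, B.~Li, N.~Pant, K.~Pratt and R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

\bibitem[AV26]{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem[BCNP14]{BCNP14} J.~Barbay, T.~M.~Chan, G.~Navarro and P.~P\'erez-Lantero. Maximum-weight planar boxes in $O(n^2)$ time (and better). \emph{Information Processing Letters} 114:437--445, 2014.

\bibitem[BDT16]{BDT16} A.~Backurs, N.~Dikkala and C.~Tzamos. Tight hardness results for maximum weight rectangles. \emph{ICALP}, 2016. arXiv:1602.05837.

\bibitem[CDP+09]{CDP09} C.~Cort\'es, J.~M.~D\'iaz-B\'a\~nez, P.~P\'erez-Lantero, C.~Seara, J.~Urrutia and I.~Ventura. Bichromatic separability with two boxes: a general approach. \emph{Journal of Algorithms}, 2009.

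\bibitem[Cha13]{Cha13} T.~M.~Chan. Klee's measure problem made easy. \emph{FOCS}, 2013.

\bibitem[CIMY26a]{CIMY26a} T.~M.~Chan, R.~Itakura, Z.~Ma and Y.~Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.

\bibitem[CIMY26b]{CIMY26b} T.~M.~Chan, R.~Itakura, Z.~Ma and Y.~Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813, 2026.

\bibitem[Cop82]{Cop82} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM Journal on Computing} 11(3):467--471, 1982.

\bibitem[CVX22]{CVX22} T.~M.~Chan, V.~Vassilevska Williams and Y.~Xu. Hardness for triangle problems under even more believable hypotheses: reductions from real APSP, real 3SUM, and OV. \emph{STOC}, 2022.

\bibitem[DGM96]{DGM96} D.~P.~Dobkin, D.~Gunopulos and W.~Maass. Computing the maximum bichromatic discrepancy, with applications to computer graphics and machine learning. \emph{Journal of Computer and System Sciences}, 1996.

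\bibitem[Fis26]{Fis26} N.~Fischer. The hyperclique hypothesis is false. arXiv:2611.03880, 2026.

\bibitem[Fre76]{Fre76} M.~L.~Fredman. New bounds on the complexity of the shortest path problem. \emph{SIAM Journal on Computing}, 1976.

\bibitem[GP18]{GP18} A.~Gr{\o}nlund and S.~Pettie. Threesomes, degenerates, and love triangles. \emph{Journal of the ACM}, 2018.

\bibitem[KL26]{KL26} S.~R.~Karingula and S.~Lovett. A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.

\bibitem[OY91]{OY91} M.~H.~Overmars and C.-K.~Yap. New upper bounds in Klee's measure problem. \emph{SIAM Journal on Computing}, 1991.

\bibitem[Sch81]{Sch81} A.~Sch\"onhage. Partial and total matrix multiplication. \emph{SIAM Journal on Computing} 10(3):434--455, 1981.

\bibitem[TT98]{TT98} H.~Tamaki and T.~Tokuyama. Algorithms for the maximum subarray problem based on matrix multiplication. \emph{SODA}, 1998.

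\end{thebibliography}
\end{document}
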